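\documentclass[journal,onecolumn]{IEEEtran}
\usepackage{amsmath,amsfonts,amsthm,mathtools}
\usepackage{algorithm}
\usepackage{algpseudocode}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mb}[1]{\mathbb{#1}}
\newcommand{\E}{\mb{E}}
\renewcommand{\P}{\mb{P}}
\newcommand{\aopt}{a_{\rm o}}
\newcommand{\tv}{d_{\rm TV}}
\newcommand{\eps}{\varepsilon}
\newtheorem{definition}{Definition}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
{\theoremstyle{remark}\newtheorem*{rmk*}{Remark}}

\begin{document}

\title{\LARGE\bf The Exact Value of Each Round of Communication in Multiagent Systems Design: Best Responses and Covering Problems}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Well-designed local utilities lead a team of agents to within a factor $1-1/e$ of the optimum of a covering problem, but only once the team has reached an equilibrium. This paper determines what can be achieved when each agent acts only $\kappa$ times, and what information is needed to achieve it. For every $\kappa$, the optimal worst case efficiency is exactly $1-(\kappa/(\kappa+1))^\kappa$. It is attained by best responses to utilities that depend on one visit counter per resource. Our main result is the converse: no protocol with a predetermined order of play does better, even if the agents have unlimited computing power and broadcast arbitrary messages of subexponential length. In particular, $(1+o(1))/(2e\eps)$ rounds are necessary and sufficient to come within $\eps$ of $1-1/e$. For concave welfare functions of curvature $c$, the exact value is $1-c\,(\kappa/(\kappa+1))^\kappa$. The same construction shows that the ratio $1-(p/(p+1))^p$ of the known $p$-pass streaming algorithm for maximum coverage and submodular maximisation is optimal for every $p$.
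\end{abstract}

\section{Introduction}
\IEEEPARstart{T}{eams} of sensors, vehicles or data caches often have to divide a set of resources among themselves, although no member knows what options the others have. An established approach is to assign each agent a local utility and to let the agents take turns at maximising it \cite{MW13}. The quality of the outcome then depends on the information that enters the utilities. Since information is costly to collect and to transmit, a designer needs to know which information improves the outcome, and by how much.

Paccagnan and Marden \cite{PM19} studied this question for covering problems. They focused on one system-level quantity, the \emph{cardinality}, which is the largest number of agents able to select the same resource. They showed that utilities updated during play, from local observations alone, perform as well as the best fixed utilities designed with the cardinality in hand. Like most guarantees in this area, theirs applies after convergence. A real system stops after a few rounds, and fixed utilities guarantee no more than half of the optimum after any given number of rounds \cite{Konda22,Konda24}.

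This leaves the designer with a large space of options. Utilities might change over time, depend on the entire history, or draw on detailed reports sent by the agents. What is the best performance that any such design can guarantee after $\kappa$ rounds? How much information does it take to get there? We answer both questions, and contribute as follows.

\begin{itemize}
\item[i)] We prove that the optimal efficiency after $\kappa$ rounds is
\begin{equation}\label{eq:rho}
\rho_\kappa\coloneqq 1-\Bigl(\frac{\kappa}{\kappa+1}\Bigr)^{\kappa}.
\end{equation}
A visit counter on each resource suffices to attain it. No exchange of information of subexponential length improves on it, whether or not the agents play best responses. These results form Theorem~\ref{thm:main}.
\item[ii)] We determine the optimal efficiency after $\kappa$ rounds for concave welfare functions with bounded curvature. The formula joins the known one-round and equilibrium guarantees, and is given in Theorem~\ref{thm:curv}.
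\item[iii)] We prove that a $p$-pass streaming algorithm for maximum coverage needs polynomial memory to exceed the ratio $\rho_p$. This matches the algorithm of \cite{NF18} for every $p$, and is stated in Theorem~\ref{thm:stream}.
\end{itemize}

Section~\ref{sec:model} sets up the model and reviews earlier work. Section~\ref{sec:main} presents the algorithm and the main theorem. Section~\ref{sec:hard} builds the instances behind the impossibility results, and Section~\ref{sec:beyond} treats concave welfare and data streams. All proofs are in the appendices.

\subsection*{Notation}
We write $[p]=\{1,\dots,p\}$ and $\mb{N}=\{1,2,\dots\}$. For a tuple $u$, the prefixes of length $t$ and $t-1$ are $u_{\le t}$ and $u_{<t}$. The total variation distance is $\tv$, mutual information is $I(\cdot\,;\cdot)$, and $0^0=1$.

\section{Distributed covering in finitely many rounds}\label{sec:model}
\subsection{Model}
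A \emph{covering problem} has $n$ agents, a finite set $\mc{R}$ of resources with values $v_r\ge0$, and a nonempty action set $\mc{A}^i\subseteq2^{\mc{R}}$ for each agent $i$. In an allocation $a=(a^1,\dots,a^n)$, with $a^i\in\mc{A}^i$, let $|a|_r$ be the number of agents selecting $r$. The welfare is
\[
W(a)\coloneqq\sum_{r:\,|a|_r\ge1}v_r ,
\]
and $\aopt$ denotes an allocation that maximises it. The cardinality is $k=\max_{a,r}|a|_r$. The set $\mc{A}^i$ is known to agent $i$ alone.

Play lasts $\kappa$ rounds, and each agent has one turn per round. A \emph{schedule} specifies in advance the order of the turns in each round. The order may change from round to round, and round-robin play is the case in which it does not.

\begin{definition}[Protocol]\label{def:protocol}
In a $\kappa$-round protocol with message length $b$, each agent uses its turn to append $b$ bits to a public board. At its last turn it also selects its final action. Messages and final actions are arbitrary functions of the agent's own action set, the current board and a random seed shared by all agents. These functions may depend on $n$, $\mc{R}$, the values, the cardinality and the schedule. The \emph{efficiency} of the protocol on a covering problem is $\E[W(a)]/W(\aopt)$, where $a$ is the final allocation.
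\end{definition}

Best response dynamics started from a commonly known allocation are protocols with $b=|\mc{R}|$, since each agent only has to write down its response. This remains true if the utilities are time varying, agent specific, or computed centrally from all past play. Longer messages allow an agent to report many of its actions, or any other summary of its action set.

\subsection{Related Work and Performance Guarantees}
The standard design gives agent $i$ the utility $\sum_{r\in a^i}v_rf(|a|_r)$, where $f$ is called the distribution rule. The following known facts serve as benchmarks and are not used in our proofs.

\begin{prop}[\cite{Gairing09,PM19,Konda22,Konda24}]\label{prop:known}
\leavevmode
\begin{itemize}
\item[i)] With the best distribution rule for cardinality $k$, the worst case efficiency of pure Nash equilibria decreases to $1-1/e$ as $k$ grows. The same guarantee is achieved at convergence by a rule that is updated locally and does not know $k$.
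\item[ii)] For any fixed distribution rule and any $\kappa$, the worst case efficiency after $\kappa$ rounds of round-robin best responses is at most $1/2$. One greedy round attains $1/2$.
\end{itemize}
\end{prop}

The constant $1-1/e$ is the limit of polynomial time computation unless ${\rm P}={\rm NP}$ \cite{Feige98}. The expression \eqref{eq:rho} is familiar as a performance \emph{guarantee}. It is the ratio of the multi-pass streaming algorithm of Norouzi-Fard et al.\ \cite{NF18} and of the local search of Buchbinder and Feldman \cite{BF24}. Our algorithm is a discretisation of continuous greedy \cite{CCPV11}, close to the multi-pass water-filling of Kapralov \cite{Kapralov13}. We claim no novelty for its analysis.

Much less was known about impossibility. For a single round, $1/2$ is optimal in the online setting under a complexity assumption \cite{KPV13}. It is also optimal for one-way communication and streaming, as shown by Feldman, Norouzi-Fard, Svensson and Zenklusen \cite{FNSZ20}, whose work is the closest to ours. For several passes, McGregor and Vu \cite{MV19} rule out ratios above $1-1/e$. Liu and Vondr\'ak \cite{LV19} show that $\rho_\kappa$ limits one particular family of thresholding algorithms. Other lower bounds concern rounds of \emph{simultaneous} messages \cite{Assadi17,AK18} or of parallel queries \cite{LLV20}. They do not apply here, because in a single one of our rounds every agent reacts to all its predecessors. To our knowledge, no bound below $1-1/e$ was known for general protocols or streaming algorithms with $\kappa\ge2$.

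Our construction borrows three ideas. Shrinking pools of resources, whose evolution only later agents know, appear in \cite{KPV13,FNSZ20}. Hiding one relevant sub-instance among many copies is used in \cite{Assadi17,AK18}. The information-theoretic step is a form of tree pointer jumping \cite{CCM16}, which was applied to set cover in \cite{CW16}. The new ingredient is a nested family of pools that looks the same from every position in the order. This is what produces the exact constant for every $\kappa$.

\section{The optimal efficiency after $\kappa$ rounds}\label{sec:main}
\subsection{Algorithm description and distributedness}
Each resource keeps a counter $x_r$ of all the visits it has received, and every visit lowers its worth by the factor $1-1/\kappa$. Agents best respond to these discounted values. At the end, each agent keeps one of its $\kappa$ responses at random.

\begin{algorithm}[h]
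\caption{Best responses with visit counters}\label{alg:count}
\begin{algorithmic}[1]
\State $x_r\gets0$ for all $r\in\mc{R}$
\For{$t=1,\dots,\kappa$, and each agent $i$ in the order of round $t$}
\State choose $a^i_t\in\arg\max_{a^i\in\mc{A}^i}\sum_{r\in a^i}v_r(1-1/\kappa)^{x_r}$
\State $x_r\gets x_r+1$ for all $r\in a^i_t$
\State if $t=\kappa$, draw the final action $a^i$ uniformly from $a^i_1,\dots,a^i_\kappa$, independently of the other agents
\EndFor
\end{algorithmic}
\end{algorithm}

An agent reads only the counters of resources it can select. A resource does not need to know who visits it, and nobody needs to know $n$ or $k$.

\subsection{Performance and optimality}
The next theorem is the main result of the paper. Claim i) is the guarantee of Algorithm~\ref{alg:count}, and claim ii) shows that it cannot be improved.

\begin{thm}\label{thm:main}
Let $\kappa\in\mb{N}$.
\begin{itemize}
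\item[i)] Algorithm~\ref{alg:count} has efficiency at least $\rho_\kappa$ on every covering problem and for every schedule.
\item[ii)] For every $\eps>0$ there is $\lambda>0$ such that the following holds for all sufficiently large $n$ and $m$. For every schedule and every $\kappa$-round protocol with message length at most $2^{\lambda m}$, there is a covering problem with $n$ agents and $m+1$ resources on which the efficiency is at most $\rho_\kappa+\eps$.
\end{itemize}
\end{thm}
The proof is in Appendix~\ref{app:A}, and some values of $\rho_\kappa$ are listed in Table~\ref{tb:rho}.

\begin{table}[h]
\centering
\caption{Optimal worst case efficiency after $\kappa$ rounds}\label{tb:rho}
\begin{tabular}{c|ccccccc}
$\kappa$ & $1$ & $2$ & $3$ & $4$ & $5$ & $10$ & $\infty$\\\hline
$\rho_\kappa$ & $0.500$ & $0.556$ & $0.578$ & $0.590$ & $0.598$ & $0.614$ & $0.632$
\end{tabular}
\end{table}

\begin{rmk*}
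Since $\rho_\kappa=1-1/e-1/(2e\kappa)+O(\kappa^{-2})$, reaching efficiency $1-1/e-\eps$ takes $(1+o(1))/(2e\eps)$ rounds as $\eps\to0$. In the worst case, one more round with visit counters is therefore worth more than any subexponential amount of additional information within the rounds already played. Claim ii) uses no complexity assumption.
\end{rmk*}

\begin{rmk*}
Claim ii) has two restrictions. First, the hard instances have large cardinality, so better guarantees are not excluded for small $k$. Second, the schedule is deterministic. This is essential, because a uniformly random order already allows more than $1/2$ in one round \cite{BFFG20}.
\end{rmk*}

\section{A family of hard instances}\label{sec:hard}
\subsection{Informal description}
Consider first one round, with the agents in a line. Each resource becomes available at a uniformly random position. At each position from then on it is claimed with a small probability $q$, and once claimed it is no longer available. The resources claimed at the position of an agent form its \emph{true} action. The true actions are disjoint and cover almost everything.

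Each agent also has many \emph{decoys}, each of which contains every available resource with probability $q$. Only the action sets of later agents reveal which action is the true one. A resource that stays available for $L$ positions is hit by the selected decoys roughly a Poisson number of times with mean $qL$. As $qL$ is nearly exponential with mean one, the resource is missed with probability about $1/2$.

For $\kappa$ rounds we nest this picture $\kappa$ times. Each agent is replaced by a group, and each of its actions by a full copy of the next level. One round of communication identifies the true copy at only one more level. If a fraction $\theta_t$ of the agents selects decoys of level $t$, a resource is missed with probability about $\prod_t(1+\theta_t)^{-1}\ge(1+1/\kappa)^{-\kappa}$. The random starting positions ensure that nothing is gained by treating early and late agents differently.

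\subsection{Construction}
Fix $\kappa\in\mb{N}$ and $\delta\in(0,1/10]$, and set
\[
q=\delta,\qquad G=\lceil\kappa/\delta^2\rceil,\qquad h=G^\kappa,\qquad \Lambda=\frac{h^3(\kappa G+1)}{\delta^2},\qquad \gamma=\frac{\delta^2}{\kappa^3h^34^h}.
\]
Let $M\ge4h$ and $m\ge\Lambda\ln M$ be integers. There are $m$ resources of value one, and a resource $r_0$ of value zero. Every agent has the action $\{r_0\}$, so the cardinality is always $n$.

\emph{Agents.} We call $h$ of the agents \emph{active}, and label them with the tuples $i\in[G]^\kappa$. The others have no further action. The labels must have the following property:
\begin{equation}\label{eq:order}
\text{if } i_{<t}=i'_{<t}\text{ and } i_t<i'_t,\text{ then $i$ moves before $i'$ in round $t$.}
\end{equation}
For round-robin play the lexicographic labelling works. Lemma~\ref{lem:schedule} provides such labels for any schedule, if $n$ is large enough.

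\emph{Pointers.} For each $t\in[\kappa]$ and $u\in[G]^t$ there is a table $\sigma_u:[M]^{t-1}\to[M]$. We write $\sigma$ for the collection of all tables. The \emph{true path} $j^\star(u)\in[M]^t$ of $u$ is defined recursively, starting from the empty tuple, by
\[
j^\star(u)=\bigl(j^\star(u_{<t}),\ \sigma_u(j^\star(u_{<t}))\bigr).
\]
A pair $(i,j)\in[G]^\kappa\times[M]^\kappa$ is \emph{true} if $j=j^\star(i)$, and is a \emph{decoy} otherwise.

\emph{Resources.} A random resource $\omega$ consists of starting positions $\alpha_1,\dots,\alpha_\kappa$, uniform in $[G]$, and of coins $\xi(u;j)\in\{0,1\}$ for $t\in[\kappa]$, $u\in\mb{N}^t$, $j\in[M]^t$. Each coin equals one with probability $q$, and all these variables are independent. For $(i,j)\in[G]^\kappa\times[M]^\kappa$, let $E(i,j)$ be the event that, for every $t\in[\kappa]$,
\begin{equation}\label{eq:event}
\begin{aligned}
&\alpha_t\le i_t,\qquad \xi(i_{\le t};j_{\le t})=1,\qquad\text{and}\\
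&\xi\bigl(u;(j_{<t},\sigma_u(j_{<t}))\bigr)=0\quad\text{for all } u=(i_{<t},g)\text{ with }\alpha_t\le g<i_t .
\end{aligned}
\end{equation}
We fix, independently of $\sigma$, outcomes $\omega_1,\dots,\omega_m$ that are \emph{representative} in the following sense. For every $\sigma$ and every union of at most $h$ events $E(i,j)$, the fraction of these outcomes lying in the union is within $\delta/h$ of its probability. We then set
\[
R(i,j)\coloneqq\{r\in[m]:\ \omega_r\in E(i,j)\}.
\]

\emph{Action sets.} Given bits $z(i,j)\in\{0,1\}$, active agent $i$ has the actions $\{r_0\}$ and $R(i,j)$ for all $j$ with $z(i,j)=1$. By \eqref{eq:event}, its action set depends only on its own bits and on the tables
\begin{equation}\label{eq:knows}
\sigma_{(i_{<t},\,g)},\qquad t\in[\kappa],\quad g<i_t .
\end{equation}

\emph{Distributions.} Draw all table entries and all bits independently and uniformly, and let $y_i\coloneqq z(i,j^\star(i))$. The distribution $\mc{D}_1$ is obtained by conditioning on $y_i=1$ for all $i$, so that all true actions are present. The distribution $\mc{D}_0$ is obtained by conditioning on $y_i=0$ for all $i$, so that only decoys are present.

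\subsection{Properties}
The two distributions have very different optima, but $\kappa$ rounds are not enough to tell them apart.

\begin{prop}\label{prop:hard}
Representative outcomes exist, and the following statements hold.
\begin{itemize}
\item[i)] For every $\sigma$, the $h$ true sets $R(i,j^\star(i))$ cover at least $(1-2\delta)m$ resources.
\item[ii)] For every $\sigma$, any collection of at most $h$ decoy sets covers at most $(\rho_\kappa+3\delta)m$ resources, even if several belong to the same agent. Every set $R(i,j)$ has at most $(1+\delta)m/h$ elements.
\item[iii)] Consider a $\kappa$-round protocol with message length $b\le\gamma M$, and let $\Pi$ be its final board. The joint laws of $\Pi$, $\sigma$ and the seed under $\mc{D}_0$ and under $\mc{D}_1$ are at total variation distance at most $\delta$. This holds even if each agent is given its bits and the tables \eqref{eq:knows}.
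\end{itemize}
\end{prop}
The proof is in Appendix~\ref{app:A}.

\section{Beyond covering games}\label{sec:beyond}
\subsection{Concave welfare functions}
Let $W(a)=\sum_rw_r(|a|_r)$, where each $w_r$ is non-decreasing and concave on $\{0,1,\dots\}$, with $w_r(0)=0$. The \emph{curvature} is at most $c\in[0,1]$ if $w_r(j+1)-w_r(j)\ge(1-c)w_r(1)$ for all $r$ and $j$. Covering problems have $c=1$. The best fixed utilities guarantee $1-c/2$ after one round \cite{Konda22} and $1-c/e$ at equilibrium \cite{CPM21}.

Write $w_r(j)=\ell_rj+g_r(j)$ with $\ell_r=(1-c)w_r(1)$. Let $B_x$ be binomial with parameters $x$ and $1/\kappa$. In round $t$ we replace the utility of Algorithm~\ref{alg:count} by
\begin{equation}\label{eq:curvutil}
\sum_{r\in a^i}\bigl(\ell_r+\beta_t\,p_r(x_r)\bigr),\qquad
p_r(x)\coloneqq\E[g_r(B_x+1)-g_r(B_x)],\qquad
\beta_t\coloneqq\Bigl(\frac{\kappa}{\kappa+1}\Bigr)^{\kappa-t+1}.
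\end{equation}
The weights $\beta_t$ follow an idea of Feldman \cite{Feldman21}.

\begin{thm}\label{thm:curv}
For problems of curvature at most $c$, and with the utilities \eqref{eq:curvutil}, both claims of Theorem~\ref{thm:main} hold with $\rho_\kappa$ replaced by
\[
1-c\Bigl(\frac{\kappa}{\kappa+1}\Bigr)^\kappa .
\]
\end{thm}

\subsection{Data streams}
In the streaming version of maximum coverage, subsets of a universe arrive one at a time, each with an identifier. An algorithm with limited memory reads the stream $p$ times, in the same order. It must find $h$ sets whose union is close in size to the optimum ${\rm OPT}$.

\begin{thm}\label{thm:stream}
For every $p\in\mb{N}$ and $\eps>0$ there is $h$ such that the following holds as $S\to\infty$. Consider streams of at most $S$ subsets of a universe of size $O(\log S)$. Suppose that a randomised $p$-pass algorithm, on every such stream and with probability at least $2/3$, returns the identifiers of at most $h$ sets of the stream that cover at least $(\rho_p+\eps)\,{\rm OPT}$ elements. Then it uses $\Omega(S^{1/p})$ bits of memory. The same bound holds if it only has to return a number in $[(\rho_p+\eps)\,{\rm OPT},\,{\rm OPT}]$. The implied constants depend only on $p$ and $\eps$.
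\end{thm}
The proofs of both theorems are in Appendix~\ref{app:A}.

\begin{rmk*}
The algorithm of \cite{NF18} attains $\rho_p-\eps$ in $p$ passes for every monotone submodular function, and the number of elements it stores does not depend on $S$. Coverage functions are monotone submodular, and each of our sets can be stored in $O(\log S)$ bits. Hence $\rho_p$ is the exact threshold for both problems, for algorithms that evaluate the objective on stored elements. The threshold $1/2$ for $p=1$ is due to \cite{FNSZ20}.
\end{rmk*}

\section{Conclusion}
We determined the best efficiency that a team of agents can guarantee in a covering problem after any given number of rounds, over all utility designs and all communication protocols with subexponential messages. The optimum is attained with one counter per resource, so richer information does not help in the worst case. The result extends to concave welfare functions and gives the exact tradeoff between passes and approximation for maximum coverage in data streams. The exact efficiency when both the number of rounds and the cardinality are bounded remains open.

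\appendices
\section{}\label{app:A}
The proofs below use Lemmas~\ref{lem:cover}--\ref{lem:schedule}, which are stated and proved in Appendix~\ref{app:B}.

\section*{Proof of Proposition \ref{prop:hard}}
\begin{proof}
We first show that representative outcomes exist. The event $E(i,j)$ is determined by $i$, by $j$ and by at most $\kappa(G-1)$ table entries. As $\sigma$ varies, there are thus at most $hM^{\kappa G}$ such events, and at most $(2hM^{\kappa G})^h$ unions of at most $h$ of them. Draw $\omega_1,\dots,\omega_m$ independently. By Hoeffding's inequality, the probability that they are not representative is at most
\[
2\,(2hM^{\kappa G})^h\,e^{-2m\delta^2/h^2}\le M^{h(\kappa G+1)}\,M^{-2h(\kappa G+1)}<1,
\]
where we used $M\ge4h$ and $m\ge\Lambda\ln M$. Claims i) and ii) now follow from Lemma~\ref{lem:cover}.

iii) It suffices to prove the bound for each value of the seed, so we assume that the protocol is deterministic. We work with unconditioned tables and bits. The variables $y_i$ are then independent uniform bits, and they are independent of $\sigma$.

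Fix an active agent $i$ and define
\[
X_t\coloneqq\sigma_{i_{\le t}}\quad(t\in[\kappa]),\qquad X_{\kappa+1}\coloneqq z(i,\cdot).
\]
Condition on all other tables and on the bits $z_{-i}$ of all other agents. By \eqref{eq:knows}, the table $X_t$ with $t\le\kappa$ enters only the inputs of the agents in
\[
P_t\coloneqq\{i':\ i'_{<t}=i_{<t},\ i'_t>i_t\},
\]
while $X_{\kappa+1}$ enters only the input of $P_{\kappa+1}\coloneqq\{i\}$. These groups are disjoint, and we regard each as a single player, who is silent if the group is empty. All remaining agents have fixed inputs, so their messages can be recomputed from the earlier board and may be omitted.

The players write at most $B=\kappa hb$ bits. Every member of $P_{t+1}$ has a label starting with $i_{\le t}$. By \eqref{eq:order}, it moves before every member of $P_t$ in round $t$. Following the pointers $X_1,\dots,X_\kappa$ gives the path $j^\star(i)$, at which $X_{\kappa+1}$ takes the value $y_i$. Lemma~\ref{lem:pointer} therefore applies, and averaging over the conditioning gives
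\begin{equation}\label{eq:bit}
\E\bigl|\P(y_i=1\mid\Pi,\sigma,z_{-i})-\tfrac12\bigr|\le\eta\coloneqq\kappa\sqrt{\frac{\kappa hb}{2M}} .
\end{equation}

The vector $y_{-i}$ is a function of $(\sigma,z_{-i})$. By Jensen's inequality, \eqref{eq:bit} still holds with $y_{-i}$ in place of $z_{-i}$. Let $\mu_y$ be the law of $(\Pi,\sigma)$ given the vector $y\in\{0,1\}^h$. By Bayes' rule, the resulting inequality reads
\[
\frac{1}{2^{h-1}}\sum_{y_{-i}}\tfrac12\,\tv\bigl(\mu_{(0,y_{-i})},\mu_{(1,y_{-i})}\bigr)\le\eta .
\]
Hence changing one coordinate of $y$ moves $\mu_y$ by at most $2^h\eta$. Changing all $h$ coordinates in turn gives $\tv(\mu_{(0,\dots,0)},\mu_{(1,\dots,1)})\le h2^h\eta$. This is at most $\delta$ when $b\le\gamma M$.
\end{proof}

\section*{Proof of Theorem \ref{thm:main}}
\begin{proof}
i) Let $\Phi=\sum_rv_r(1-(1-1/\kappa)^{x_r})$, and let $\Phi_t$ and $x_r(t)$ denote the values at the end of round $t$, with $\Phi_0=0$. Each turn increases $\Phi$ by $1/\kappa$ times the utility of the chosen response. That utility is at least the utility of $\aopt^i$, and the counters never decrease. Hence
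\[
\kappa(\Phi_t-\Phi_{t-1})\ge\sum_i\sum_{r\in\aopt^i}v_r(1-1/\kappa)^{x_r(t)}\ge W(\aopt)-\Phi_t .
\]
Rearranging gives $W(\aopt)-\Phi_t\le\frac{\kappa}{\kappa+1}(W(\aopt)-\Phi_{t-1})$, so that $\Phi_\kappa\ge\rho_\kappa W(\aopt)$.

Let $s_{ir}$ be the number of responses of agent $i$ that contain $r$. The final draws are independent and do not affect the counters. So $r$ is left uncovered with probability
\[
\prod_i(1-s_{ir}/\kappa)\le\prod_i(1-1/\kappa)^{s_{ir}}=(1-1/\kappa)^{x_r(\kappa)} .
\]
It follows that $\E[W(a)]\ge\Phi_\kappa$.

ii) We may assume $\eps\le1/3$. Use the construction of Section~\ref{sec:hard} with $\delta=\eps/8$ and $M=\lfloor e^{m/\Lambda}\rfloor$, taking the labels from Lemma~\ref{lem:schedule}. All the instances have the same agents, resources, values and cardinality. Set $\lambda=1/\Lambda$.

Modify the protocol so that each agent also writes its final action in its last message. The message length is then at most $2^{\lambda m}+m+1$. For large $m$ this is at most $\gamma M$, and also $M\ge4h$. The welfare $W(a)$ is now a function of the board.

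Under $\mc{D}_0$ we always have $W(a)\le(\rho_\kappa+3\delta)m$, by claim ii) of Proposition~\ref{prop:hard}. By claim iii), the same inequality holds under $\mc{D}_1$ with probability at least $1-\delta$. By claim i), $W(\aopt)\ge(1-2\delta)m$ under $\mc{D}_1$. The average efficiency under $\mc{D}_1$ is therefore at most
\begin{equation}\label{eq:final}
\frac{\rho_\kappa+3\delta}{1-2\delta}+\delta\le\rho_\kappa+8\delta=\rho_\kappa+\eps ,
\end{equation}
and some instance has efficiency no larger than the average.
\end{proof}

\section*{Proof of Theorem \ref{thm:curv}}
\begin{proof}
i) Write $W(a)=\ell(a)+g(a)$, where $\ell(a)=\sum_r\ell_r|a|_r$ and $g(a)=\sum_rg_r(|a|_r)$. Each $g_r$ is non-decreasing and concave, so $p_r$ is non-negative and non-increasing. Since $w_r(j)\le jw_r(1)$, we also have $g(a)\le cW(a)$.

Let $\Psi_t$ be the value of $\sum_r\E[g_r(B_{x_r})]$ at the end of round $t$, with $\Psi_0=0$. A visit to $r$ raises this sum by $p_r(x_r)/\kappa$. For every integer $s\ge0$, monotonicity and concavity give
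\[
g_r(s)\le\E[g_r(B_x+s)]\le\E[g_r(B_x)]+s\,p_r(x).
\]
Let $a_t$ be the profile of responses in round $t$. Comparing each response with $\aopt^i$ and summing over the agents yields
\[
\ell(a_t)+\beta_t\kappa(\Psi_t-\Psi_{t-1})\ge\ell(\aopt)+\beta_t\sum_r|\aopt|_r\,p_r(x_r(t))\ge\ell(\aopt)+\beta_t\bigl(g(\aopt)-\Psi_t\bigr).
\]
We have $(\kappa+1)\beta_t=\kappa\beta_{t+1}$, $\beta_{\kappa+1}=1$ and $\sum_{t=1}^\kappa\beta_t=\kappa\rho_\kappa$. Summing over $t$, the terms in $\Psi$ telescope, and we obtain
\[
\frac1\kappa\sum_{t=1}^\kappa\ell(a_t)+\Psi_\kappa\ge\ell(\aopt)+\rho_\kappa\,g(\aopt)\ge\bigl(1-c(1-\rho_\kappa)\bigr)W(\aopt).
\]

The first term on the left equals $\E[\ell(a)]$. It remains to show that $\E[g(a)]\ge\Psi_\kappa$. The final load of $r$ is a sum of independent Bernoulli variables with means $s_{ir}/\kappa$, where $s_{ir}$ is as in the proof of Theorem~\ref{thm:main}. Any concave $F$ satisfies $F(s)\le F(0)+s(F(1)-F(0))$ for integers $s\ge0$. So replacing one of these Bernoulli variables by an independent copy of $B_{s_{ir}}$, which has the same mean, cannot increase the expectation of $g_r$. After all the replacements the load has the law of $B_{x_r(\kappa)}$, as required.

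ii) Use the instances of Theorem~\ref{thm:main}, with $w_{r_0}=0$ and $w_r(j)=(1-c)j+c\min\{1,j\}$ for $r\in[m]$. The curvature is at most $c$. Under $\mc{D}_1$ we still have $W(\aopt)\ge(1-2\delta)m$. Under $\mc{D}_0$, claim ii) of Proposition~\ref{prop:hard} bounds the welfare of every allocation by
\[
(1-c)(1+\delta)m+c(\rho_\kappa+3\delta)m\le\bigl(1-c(1-\rho_\kappa)+3\delta\bigr)m .
\]
We conclude as in \eqref{eq:final}.
\end{proof}

\section*{Proof of Theorem \ref{thm:stream}}
\begin{proof}
We may assume $\eps\le1/3$. Use the construction with $\kappa=p$, $\delta=\eps/8$, $n=h$ agents in lexicographic order, $M=\lfloor(S/h)^{1/p}\rfloor$ and $m=\lceil\Lambda\ln M\rceil$. In the stream, each agent $i$ in turn lists the sets $R(i,j)$ with $z(i,j)=1$, under the identifiers $(i,j)$. There are at most $hM^p\le S$ sets.

A $p$-pass algorithm with $b$ bits of memory gives a $p$-round protocol with message length $b$: each agent runs the algorithm on its part of the stream and writes down the memory contents. The output is a function of the board and the seed.

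Under $\mc{D}_1$ we have $(\rho_p+\eps)\,{\rm OPT}\ge(\rho_p+\eps)(1-2\delta)m>(\rho_p+3\delta)m$. By claim ii) of Proposition~\ref{prop:hard}, a correct list of identifiers must then contain a true pair. Under $\mc{D}_0$ a correct list contains no true pair, because none occurs in the stream. Likewise, a correct estimate exceeds $(\rho_p+3\delta)m$ under $\mc{D}_1$, and does not under $\mc{D}_0$.

In both cases, an event determined by the board, $\sigma$ and the seed has probability at least $2/3$ under $\mc{D}_1$ and at most $1/3$ under $\mc{D}_0$. Since $\delta<1/3$, claim iii) of Proposition~\ref{prop:hard} forces $b>\gamma M=\Omega(S^{1/p})$.
\end{proof}

\section{Lemmata}\label{app:B}
\begin{lemma}\label{lem:cover}
Fix $\sigma$, and take probabilities over the random resource $\omega$.
\begin{itemize}
\item[i)] Each event $E(i,j)$ has probability at most $1/h$.
\item[ii)] The union of the events $E(i,j^\star(i))$ over $i\in[G]^\kappa$ has probability at least $1-\delta$.
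\item[iii)] If $\mc{S}$ is a set of at most $h$ decoys, then $\P\bigl(\bigcup_{(i,j)\in\mc{S}}E(i,j)\bigr)\le\rho_\kappa+2\delta$.
\end{itemize}
\end{lemma}
\begin{proof}
i) The conditions \eqref{eq:event} for different levels $t$ involve different variables. The condition at level $t$ has probability $\sum_{s=1}^{i_t}\frac1G\,q(1-q)^{i_t-s}\le1/G$.

ii) Extend the definition of $j^\star(u)$ to all $u\in\mb{N}^t$, $t\in[\kappa]$, by setting $\sigma_u\equiv1$ for $u\notin[G]^t$. Call $\xi^\star(u)\coloneqq\xi(u;j^\star(u))$ the \emph{true coin} of $u$. Define recursively
\[
d_t\coloneqq\min\{g\ge\alpha_t:\ \xi^\star(d_1,\dots,d_{t-1},g)=1\},\qquad L_t\coloneqq d_t-\alpha_t+1 .
\]
Each level inspects new coins. Hence $\alpha_1,\dots,\alpha_\kappa,L_1,\dots,L_\kappa$ are independent, and each $L_t$ is geometric on $\mb{N}$ with parameter $q$.

Induction on $t$ shows the following. If $j_{\le t}=j^\star(i_{\le t})$, then \eqref{eq:event} holds at levels $1,\dots,t$ exactly when $d_{\le t}=i_{\le t}$. The union in claim ii) is therefore the event that $d_t\le G$ for all $t$. Finally,
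\[
\P(d_t>G)=\frac1G\sum_{s=1}^G(1-q)^{G-s+1}\le\frac1{qG}\le\frac\delta\kappa .
\]

iii) The proof has three steps. We show that decoys behave almost independently, linearise the resulting bound, and check that all decoys obey the same bound in the linearised expression.

\emph{Step 1.} Let $\mc{F}$ be generated by the starting positions and all the true coins. For a decoy $(i,j)$, let $t$ be the first level at which $j$ differs from $j^\star(i)$, and call $\nu=(i_{\le t};j_{\le t})$ its \emph{root}. The event $E(i,j)$ depends on $\mc{F}$, on the coin $\xi(\nu)$, and on coins whose two indices extend those of $\nu$. Neither $\xi(\nu)$ nor any of these further coins is a true coin. Reading \eqref{eq:event} level by level gives
\begin{equation}\label{eq:cond}
p_{ij}\coloneqq\P(E(i,j)\mid\mc{F})=\prod_{s<t}\mathbf{1}\{d_s=i_s\}\cdot q\,\mathbf{1}\{\alpha_t\le i_t\le d_t\}\cdot\prod_{s>t}\mathbf{1}\{\alpha_s\le i_s\}\,q(1-q)^{i_s-\alpha_s}.
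\end{equation}

Every proper prefix of a root indexes a true coin, so no root extends another. Different roots thus involve disjoint sets of coins outside $\mc{F}$. Let $U_\nu$ be the union of the events $E(i,j)$ over the decoys in $\mc{S}$ with root $\nu$. Given $\mc{F}$, the events $U_\nu$ are independent. Each has conditional probability at most $q$, because it requires $\xi(\nu)=1$. For $0\le x\le q\le1/2$ we have $1-x\ge e^{-(1+q)x}$. Together with the union bound within each root, this gives
\[
\P\Bigl(\bigcup_\nu U_\nu\Bigm|\mc{F}\Bigr)\le1-e^{-X},\qquad X\coloneqq(1+q)\sum_{(i,j)\in\mc{S}}p_{ij}.
\]

\emph{Step 2.} Define
\[
Y\coloneqq\frac q\kappa\sum_{t=1}^\kappa L_t,\qquad\varphi\coloneqq\E[e^{-qL_1/\kappa}],\qquad\psi\coloneqq\E[qL_1e^{-qL_1/\kappa}].
\]
By independence, $\E[e^{-Y}]=\varphi^\kappa$ and $\E[Ye^{-Y}]=\psi\varphi^{\kappa-1}$. By convexity, $e^{-X}\ge e^{-Y}(1+Y-X)$. Therefore
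\begin{equation}\label{eq:tangent}
\P\Bigl(\bigcup_\nu U_\nu\Bigr)\le1-\varphi^\kappa-\psi\varphi^{\kappa-1}+(1+q)\sum_{(i,j)\in\mc{S}}\E[e^{-Y}p_{ij}].
\end{equation}

\emph{Step 3.} By \eqref{eq:cond}, $e^{-Y}p_{ij}$ is a product of independent factors, where the factor of level $s$ depends only on $(\alpha_s,L_s)$. We bound their means by conditioning on $L_s$.
\begin{itemize}
\item For $s<t$, at most one value of $\alpha_s$ gives $d_s=i_s$. The mean is at most $\varphi/G$.
\item For $s=t$, at most $L_t$ values of $\alpha_t$ give $\alpha_t\le i_t\le d_t$. The mean is at most $\psi/G$.
\item For $s>t$, the term $\mathbf{1}\{\alpha_s\le i_s\}q(1-q)^{i_s-\alpha_s}$ is independent of $L_s$ and has mean at most $1/G$. The mean is at most $\varphi/G$.
\end{itemize}
Hence $\E[e^{-Y}p_{ij}]\le\psi\varphi^{\kappa-1}/h$ for every decoy, whatever its agent and its level. We have $|\mc{S}|\le h$, $\varphi\le1$ and $\psi\le\E[qL_1]=1$. The right hand side of \eqref{eq:tangent} is thus at most $1-\varphi^\kappa+q$.

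Summing the geometric series, and using $e^x\le1+x+x^2$ on $[0,1]$, we get
\[
\frac1\varphi=1+\frac{e^{q/\kappa}-1}{q}\le1+\frac{1+q}{\kappa}\le\Bigl(1+\frac1\kappa\Bigr)\Bigl(1+\frac q\kappa\Bigr).
\]
So $\varphi^\kappa\ge(1-\rho_\kappa)e^{-q}\ge1-\rho_\kappa-q$, and the claim follows from $q=\delta$.
\end{proof}

The next lemma is a distributional version of the tree pointer jumping bound of \cite{CCM16}. We prove the form we need, in the style of \cite{NW93,Yeh20}.

\begin{lemma}\label{lem:pointer}
Let $X_t:[M]^{t-1}\to[M]$ for $t\in[\kappa]$, and $X_{\kappa+1}:[M]^\kappa\to\{0,1\}$, be tables with independent uniform entries. Define $J_t=X_t(J_{<t})$. Player $t$ holds $X_t$. The players write on a board for $\kappa$ rounds, in a fixed order, using messages of fixed lengths and at most $B$ bits in total. Each message is a function of the writer's table and of the current board. Assume that in round $t$ all messages of player $t+1$ precede all messages of player $t$. Then the final board $\Pi$ satisfies
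\[
\E\bigl|\P(J_{\kappa+1}=1\mid\Pi,X_1,\dots,X_\kappa)-\tfrac12\bigr|\le\kappa\sqrt{\frac{B}{2M}} .
\]
\end{lemma}
\begin{proof}
Fixing an initial segment of the board imposes a separate condition on each table. So does fixing $J_{\le t}=j$, which means $X_s(j_{<s})=j_s$ for each $s\le t$. Under any such conditioning the tables remain independent. Moreover, the conditional law of a table does not change when we additionally reveal subsequent messages of other players, or pointers $J_s$ read from other tables.

Let $\Pi_t$ be the board after round $t$, with $\Pi_0$ empty. For $0\le t\le\kappa$, let $\Delta_t$ be the expected total variation distance between the law of $J_{t+1}$ given $(\Pi_t,J_{\le t})$ and the uniform law. Then $\Delta_0=0$. Since $X_{\kappa+1}$ is independent of the other tables given $\Pi$, the quantity in the lemma equals $\Delta_\kappa$. It suffices to show that $\Delta_t\le\Delta_{t-1}+\sqrt{B/(2M)}$ for $t\in[\kappa]$.

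Let $\Pi'$ be the board at a moment of round $t$ when player $t+1$ has finished and player $t$ has not started. Set $Z=(\Pi',J_{<t})$ and $V_j=X_{t+1}(J_{<t},j)$ for $j\in[M]$. Let $D(Z,j)\in[0,1]$ be the distance between the law of $V_j$ given $Z$ and the uniform law.

Player $t+1$ writes nothing between $\Pi'$ and $\Pi_t$, and $J_t$ is read from $X_t$. Hence $\Delta_t=\E[D(Z,J_t)]$. Player $t$ writes nothing between $\Pi_{t-1}$ and $\Pi'$. Hence the law of $J_t$ given $Z$ equals its law given $(\Pi_{t-1},J_{<t})$, which is at expected distance $\Delta_{t-1}$ from uniform. It follows that
\[
\Delta_t\le\Delta_{t-1}+\frac1M\sum_{j=1}^M\E[D(Z,j)].
\]

The variables $V_1,\dots,V_M$ are independent and uniform, and they are jointly independent of $J_{<t}$. Measuring information in nats, we therefore have
\[
\sum_{j=1}^MI(V_j;Z)\le I(V_1,\dots,V_M;Z)=I(V_1,\dots,V_M;\Pi'\mid J_{<t})\le B .
\]
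The inequalities of Pinsker and Jensen now give
\[
\frac1M\sum_{j=1}^M\E[D(Z,j)]\le\Bigl(\frac1{2M}\sum_{j=1}^MI(V_j;Z)\Bigr)^{1/2}\le\sqrt{\frac{B}{2M}} .\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:schedule}
If $n\ge h^{2^{\kappa-1}}$, then for every schedule there are $h$ agents that can be labelled with the elements of $[G]^\kappa$ so that \eqref{eq:order} holds.
\end{lemma}
\begin{proof}
By the Erd\H{o}s--Szekeres theorem \cite{ES35}, every sequence of $s^2$ distinct numbers has a monotone subsequence of length $s$. Applying it to rounds $2,\dots,\kappa$ in turn leaves $h$ agents whose order in each round is either their order in round one or its reverse.

Number these agents $0,\dots,h-1$ in the order of round one. Let $e_1,\dots,e_\kappa$ be the digits of an agent's number in base $G$, starting from the most significant. Set $i_t=1+e_t$ if round $t$ follows the order of round one, and $i_t=G-e_t$ otherwise. If two labels first differ in coordinate $t$, then the digit $e_t$ decides the order of the two agents in round one. Property \eqref{eq:order} follows.
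\end{proof}

\end{document}
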